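\documentclass{amsart}
\usepackage{amssymb,euscript,hyperref}
\numberwithin{equation}{section}
\renewcommand{\thesubsection}{\arabic{section}\alph{subsection}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{setup}[theorem]{Setup}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\bQ}{\mathbb Q}
\newcommand{\bR}{\mathbb R}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\scrA}{\EuScript A}
\newcommand{\scrB}{\EuScript B}
\newcommand{\scrC}{\EuScript C}
\newcommand{\scrD}{\EuScript D}
\newcommand{\scrF}{\EuScript F}
\newcommand{\scrH}{\EuScript H}
\newcommand{\scrI}{\EuScript I}
\newcommand{\scrO}{\EuScript O}
\newcommand{\scrQ}{\EuScript Q}
\newcommand{\scrR}{\EuScript R}
\newcommand{\scrU}{\EuScript U}
\newcommand{\scrX}{\EuScript X}
\newcommand{\fm}{\mathfrak m}
\newcommand{\frakg}{\mathfrak g}
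\newcommand{\op}{\mathrm{op}}
\newcommand{\aug}{\mathrm{aug}}
\newcommand{\half}{{\textstyle\frac12}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tame}{\mathsf t}
\newcommand{\spl}{\mathsf s}

\title{Pre-Calabi-Yau structures associated to Lefschetz fibrations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove Seidel's conjecture that the Fukaya category of a Lefschetz fibration has a geometrically defined pre-Calabi-Yau structure, whose double is the Fukaya category of the fibre as a cyclic $A_\infty$-category. Curvature terms are allowed. With integer coefficients, we show that restriction to the fibre has a strong relative Calabi-Yau structure.
\end{abstract}
\maketitle

\section{Introduction}
In \cite{seidel06}, Seidel raised the question of recovering the Fukaya category of the fibre of a Lefschetz fibration from Floer theory in the total space. He has since described it as a bimodule \cite{I,V} and, in a situation without curvature, as an $A_\infty$-category \cite{VI}. These descriptions leave out its Calabi-Yau structure. In \cite[Remark 1.2]{V} he conjectured a complete answer. Holomorphic discs should define a pre-Calabi-Yau structure on the category of the fibration, and the double of that structure should be the category of the fibre, as a cyclic $A_\infty$-category. We prove this conjecture in the generality in which it was made.

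\subsection{Stokes' theorem}
A topological analogy explains the plan. Let $N^n$ be a compact oriented manifold with boundary. The diagonals $N \to N^k$ suggest operations on $C^*(N)$ with $k$ outputs. Together they should make the \emph{double} $C^*(N) \oplus C^*(N)^\vee[1-n]$ into a model for $C^*(\partial N)$ with its intersection pairing (compare \cite{KTV}). To see why, use a third algebra, the cone of $C^*(N,\partial N) \to C^*(N)$. It maps to $C^*(\partial N)$ by restriction, and to the double by Poincar\'e duality. The two pairings that it inherits differ by a coboundary, because
\[
\int_N d(ab) = \int_{\partial N} ab.
\]
In Floer theory, the role of $\int_N$ will be played by a count of discs without outputs, whose boundary stays on one side of a fixed fibre. The boundary term arises when such discs fall into that fibre.

\subsection{The result}
We work in the setting of \cite{V}, recalled in Section \ref{sec:data}. Thus $E^{2n}$ is a symplectic manifold with $c_1(E)=0$ and with a symplectic ample divisor $\Omega_E$. It has a proper map to the plane, which is a locally trivial symplectic fibration near infinity, with fibre $M$. From this one obtains a curved $A_\infty$-category $\scrA_q$ over $\bZ[[q]]$, a restriction functor, and a bimodule map called the diagonal class:
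\[
\scrQ_q: \scrA_q \longrightarrow \scrB_q, \qquad \delta_q: \scrA_q^\vee[-n] \longrightarrow \scrA_q.
\]
Here $\scrB_q$ is the full subcategory of the relative Fukaya category of $M$ formed by the intersections of our Lagrangian submanifolds with $M$. The auxiliary data in these definitions are taken to be generic. Theorem 1.1 of \cite{V} says that the cone of $\delta_q$ is filtered quasi-isomorphic to $\scrQ_q^*\scrB_q$, as a bimodule.

Counting discs without outputs in $M$ gives $\scrB_q$ a Calabi-Yau structure $[\omega_{\scrB}]$ of dimension $n-1$, which depends only on the fibre (Section \ref{subsec:fibre}).

\begin{theorem} \label{th:main}
Take coefficients in $\bQ[[q]]$.

(i) Counting pseudo-holomorphic discs in $E$ with $k$ outputs defines a pre-Calabi-Yau structure $\fm = \sum_{k \geq 1} \fm_k$ of dimension $n$ on $\scrA_q$. Its first term is the $A_\infty$-structure. Its second term is the symmetrization of $\delta_q$, and is homotopic to $\delta_q$. Up to gauge equivalence, $\fm$ is independent of the choices made beyond those which define $\scrA_q$.

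(ii) Let $\scrD_q = \scrA_q \oplus \scrA_q^\vee[1-n]$ be the double, with its canonical form $\omega_{\scrD}$. There is a curved $A_\infty$-category $\scrF_q \supset \scrA_q$, with filtered quasi-isomorphisms
\[
\scrB_q \xleftarrow{\;\pi\;} \scrF_q \xrightarrow{\;G\;} \scrD_q
\]
which restrict on $\scrA_q$ to $\scrQ_q$ and to the inclusion, and which satisfy $[G^*\omega_{\scrD}] = [\pi^*\omega_{\scrB}]$.

(iii) $\scrD_q$ and $\scrB_q$ are equivalent as cyclic $A_\infty$-categories. That is, there is a cyclic $A_\infty$-category with filtered quasi-isomorphisms to both, under which $\omega_{\scrD}$ and $\omega_{\scrB}$ pull back to its own pairing.
\end{theorem}

Rational coefficients are used to average over cyclic groups, and the conjecture is stated with them. Over the integers we have the following.

\begin{theorem} \label{th:integral}
Over $\bZ[[q]]$, the functor $\scrQ_q$ has a strong relative proper Calabi-Yau structure of dimension $n$. If $\kappa: \ker(\scrQ_q) \to \scrA_q^\vee[-n]$ is the resulting filtered quasi-isomorphism of bimodules, then $\delta_q\kappa$ is homotopic to the inclusion $\ker(\scrQ_q) \to \scrA_q$.
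\end{theorem}

Theorem \ref{th:integral} contains \cite[Theorem 1.1]{V}. Theorem \ref{th:main} also settles the other conjecture in \cite[Remark 1.2]{V}, about the self-duality of the cone of $\delta_q$. Both consequences are derived in Section \ref{subsec:consequences}. We rely on the foundations in \cite[Sections 3--7 and 9a]{V}, but not on the main theorem there, nor on the parametrized gluing analysis behind it.

\begin{remark}
Pre-Calabi-Yau structures were introduced, under various names, in \cite{TZ,I,KTV}. The last reference also constructs them algebraically from noncommutative Lagrangians. Relative Calabi-Yau structures are due to Brav-Dyckerhoff \cite{BD} and Katzarkov-Pandit-Spaide \cite{KPS}. The latter authors obtain one on restriction to the fibre, under additional hypotheses. Theorem \ref{th:integral} needs no hypotheses beyond the setting of \cite{V}, is integral, allows curvature, and identifies the boundary map. Related structures occur for Lagrangian cobordisms \cite{campling} and microlocal sheaves \cite{KL}. For closed manifolds, see \cite{costello,ganatra,GS}; we have not compared our conventions for $\omega_{\scrB}$ with those of the cyclic open-closed map.

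Our $\scrF_q$ is a version of the noncommutative divisor from \cite{VI}. The idea of letting chains on contractible spaces of Floer data act appears in \cite{AGV}, and our use of edge lengths follows \cite{BV}. It allows us to do without explicit parameter spaces for the $\fm_k$, such as the polytopes of \cite{PT}.
\end{remark}

\subsection{Structure of the paper}
Section \ref{sec:algebra} fixes the algebraic language. Section \ref{sec:data} introduces two classes of Cauchy-Riemann equations. Section \ref{sec:cells} constructs acyclic complexes of families of such equations, and proves the Stokes formula. Section \ref{sec:lifting} shows that structures on a Frobenius algebra lift to those complexes. The theorems are proved in Section \ref{sec:main}.

\section{Homological algebra} \label{sec:algebra}
All our categories have the same set of objects, and functors act as the identity on it. Morphism spaces are free of finite rank over $\bZ[[q]]$ or $\bQ[[q]]$. Curvature terms, of functors as well as of categories, vanish at $q=0$. A \emph{filtered quasi-isomorphism} is a functor or bimodule map whose $q=0$ reduction is a quasi-isomorphism. For bimodules, such a map has a homotopy inverse \cite[Lemma 3.4]{V}.

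\subsection{Formal geometry}
Over $\bQ$ we use the language of \cite{KS}. The shifted morphism spaces are viewed as a formal noncommutative manifold, with linear coordinates $x$. Functions and differential forms are series in $q$ and in cyclic words in the letters $x$ and $dx$. An $A_\infty$-structure is a vector field $Q$ of degree $1$ with $Q^2=0$, and a functor is a map intertwining the vector fields.

Closed two-forms make up a complex, whose differential is the Lie derivative $L_Q$. The terms of a two-form $\omega$ are the components of a bimodule map $\omega^\sharp$ from the diagonal to its dual, and $\omega \mapsto \omega^\sharp$ is a chain map. A \emph{Calabi-Yau structure} of dimension $n-1$ on $\scrB_q$ is a class $[\omega]$ in the complex of closed two-forms, such that $\omega^\sharp: \scrB_q \to \scrB_q^\vee[1-n]$ is a filtered quasi-isomorphism. A \emph{cyclic} $A_\infty$-category is one with a constant nondegenerate two-form annihilated by $L_Q$.

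The space $\scrA_q \oplus \scrA_q^\vee[1-n]$ has a canonical constant form $\omega_{\scrD} = \sum dx\,d\xi$. A function of order $k$ in the dual coordinates $\xi$ is a rotation-invariant collection of operations on $\scrA_q$ with $k$ outputs. The Poisson bracket inserts one output into one input. A \emph{pre-Calabi-Yau structure} of dimension $n$ is a function
\[
\fm = \sum_{k \geq 1} \fm_k, \qquad \{\fm,\fm\} = 0,
\]
where $\fm_k$ has order $k$, its part with $d$ inputs has degree $n(k-1) - (d+2k-4)$, and $\fm_1$ is the given $A_\infty$-structure \cite{KTV}. Its Hamiltonian vector field defines a cyclic $A_\infty$-category $\scrD_q \supset \scrA_q$, the \emph{double}. As an $\scrA_q$-bimodule, $\scrD_q$ is the cone of $\fm_2$. Gauge equivalences are generated by Hamiltonians of order $\geq 2$.

The next statement is a curved version of the Darboux argument in \cite{KS}.

\begin{lemma} \label{th:moser}
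Suppose that $\scrF_q$ has filtered quasi-isomorphisms to two categories with Calabi-Yau forms, and that the two pullbacks are cohomologous. Then there is a cyclic $A_\infty$-category $\scrH_q$, with filtered quasi-isomorphisms to both categories, such that both forms pull back to its pairing.
\end{lemma}

\begin{proof}
Homotopy transfer \cite[Section 5.4]{FOOO} gives a filtered quasi-isomorphism $\scrH_q \to \scrF_q$, where $\mu^1_{\scrH_q}$ vanishes at $q=0$. On $\scrH_q$ we get nondegenerate forms $\omega_0,\omega_1$ with $\omega_1 - \omega_0 = L_Q\theta$, where $\theta$ is closed.

Give $x$ and $dx$ weight $1$, and $q$ weight $2$. Then $Q$ raises weight. By contraction with the Euler vector field, a closed two-form has a primitive of the same weight. If $\omega$ is nondegenerate and $\beta$ is a one-form of weight $\geq 3$, the equation $\iota_{X_t}(\omega + t\,d\beta) = -\beta$ has a unique solution $X_t$, and that raises weight. Its flow is therefore defined, and pulls back $\omega + d\beta$ to $\omega$.

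Apply this once, transporting $Q$, to make $\omega_0$ constant. Then apply it to $\omega_0$ and $\beta = \pm L_Q\beta'$, where $d\beta' = \theta$. Since $L_Q$ annihilates $\beta$ and $\omega_0 + t\,d\beta$, the vector field $X_t$ commutes with $Q$. Its flow is an $A_\infty$-automorphism of $\scrH_q$ which pulls back $\omega_1$ to $\omega_0$.
\end{proof}

\subsection{Integer coefficients}
Over $\bZ$ we use \emph{cyclic cochains}. These are $\bZ[[q]]$-valued functionals on the homotopy orbits of the circle action on the non-unital Hochschild complex \cite{ganatra,GS}. A cyclic cochain is a collection of multilinear functionals, indexed by linearly ordered words. The differential is made from cyclic permutations and insertions of $A_\infty$-operations. There is a standard chain map $\phi \mapsto \phi^\sharp$ to bimodule maps from the diagonal to its dual. It is obtained by inserting one $A_\infty$-operation into $\phi$, and its leading term is $\pm\phi(\mu^2(a_2,a_1))$.

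Let $\scrQ_q: \scrA_q \to \scrB_q$ be a strict surjective functor, with kernel $\scrI_q$. A \emph{strong relative proper Calabi-Yau structure} of dimension $n$ is a pair of cyclic cochains, of degrees $-n$ and $1-n$, satisfying
\begin{equation} \label{eq:relative}
d\phi_{\scrA} = \scrQ_q^*\phi_{\scrB}, \qquad d\phi_{\scrB} = 0,
\end{equation}
and such that $\phi_{\scrB}^\sharp$ and $\kappa = \phi_{\scrA}^\sharp|\scrI_q: \scrI_q \to \scrA_q^\vee[-n]$ are filtered quasi-isomorphisms. Note that $\kappa$ is closed, by \eqref{eq:relative}. This is the definition from \cite{BD}, written out for functors of that kind.

\section{Cauchy-Riemann equations} \label{sec:data}

\subsection{Floer data}
We recall the geometry of \cite[Section 7]{V}. The base $W$ is the hyperbolic upper half-plane, and we write $y = \mathrm{im}(w)$. The Lie algebra $\frakg$ of real affine vector fields $(aw+b)\partial_w$ acts on it, with Hamiltonians $(a\,\mathrm{re}(w)+b)/y$. The map $p: E \to W$ is trivialized over $\{y \leq 4\}$, compatibly with $\Omega_E$, and $M = p^{-1}(i)$. There is a compactification $\bar E$ over the closed disc, with boundary $\partial_\infty E$.

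The objects $L$ are graded and \emph{Spin} exact Lagrangian submanifolds of $E \setminus \Omega_E$. Over $\{y \leq 1+r\}$, for some $r \in (0,1]$, such a submanifold projects to the imaginary axis. The part
\[
L^+ = L \cap p^{-1}\{y \geq 1\}
\]
is compact. Almost complex structures and Hamiltonian vector fields preserve $\Omega_E$. Outside a compact subset, the almost complex structures make $p$ holomorphic (and extend to $\bar E$), while the Hamiltonians are pulled back from those of elements of $\frakg$.

A Floer datum for $(L_0,L_1)$ consists of a $\frakg$-connection $a_t\,dt$ on $[0,1]$, a number $\alpha \in (0,\pi)$, and $(H_t,J_t)$. At infinity, $H_t$ is given by $a_t$. Near $M$, $J_t$ is a product, and $H_t$ is $\frac{\alpha}{2}|w-i|^2$ plus a function on $M$. The datum is \emph{positive} or \emph{negative} according to the sign of the image of $0 \in \bR$ under parallel transport. A chord is \emph{upper} if it lies over $\{y>1\}$, and \emph{lower} if it lies over $\{y<1\}$. For our data, each chord will be nondegenerate, and will be upper, lower, or contained in $M$. Floer differentials count strips that avoid $\Omega_E$.

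The category $\scrA_q$ is defined using positive data without lower chords. Denote its $q=0$ morphism complexes by $V^+$, and the span of the upper chords by $U^+$. Then $\scrQ_q$ is the $q$-linear extension of the projection $V^+ \to V^+/U^+$. We add a negative datum for each pair of objects.

\begin{setup} \label{th:negative}
Take an $r$ that works for both $L_0$ and $L_1$. Choose $h: W \to \bR$ which equals $-1/y$ outside a compact subset of $\{y < 1+r/4\}$, equals $\half|w-i|^2$ plus a constant near $i$, and satisfies $(\partial_y h)(iy) > 0$ for $y>1$. For small $\alpha>0$, let $H^-$ be $\alpha\,p^*h$ over $\{y \leq 1+r\}$ and outside a compact subset of $E$. The associated connection is $-\alpha\,\partial_w\,dt$.

Make the chords nondegenerate by a small compactly supported perturbation, which is a function on $M$ near that fibre, and which vanishes over the band $R = \{1+r/4 \leq y \leq 1+3r/4\}$. Choose $J^-$ to make $p$ holomorphic over $R$, and to be generic otherwise.
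\end{setup}

The flow preserves $R$. For small $\alpha$, it moves the part of the imaginary axis with $1<y \leq 1+3r/4$ off that axis, to the left, and near $i$ it turns by a small angle. Hence each chord lies above $R$, or in $M$, or is lower. Write $V^-$ for the resulting Floer complex, and $U^-$ for the span of the upper chords.

\subsection{Discs}
A \emph{boundary type} $\sigma$ describes a disc with a nonempty set of boundary punctures, and with an object attached to each boundary arc. Each puncture is an input (positive end) or an output (negative end). It also has a \emph{colour} $\pm$, which says which of the two Floer data is used there. A \emph{type} is a pair $\tau = (\sigma,m)$ with $m \geq 0$. We impose no stability condition.

A \emph{datum} of type $\tau$ consists of a Riemann surface $S$ of that shape with strip-like ends, an effective divisor $\Xi$ of degree $m$ in its interior, and $(A,K,J)$ as in \cite[Setup 7.6]{V}. Thus $A \in \Omega^1(S,\frakg)$ has curvature in $\bR^{\geq 0}\partial_w$, and agrees on the ends with the connections from the Floer data. The Hamiltonian-valued one-form $K$ is given by $A$ outside a compact subset of $E$, and $(K,J)$ converges exponentially to the Floer data on the ends. We drop the local linearity requirements of \cite{V}, and replace the conditions along $\partial S$ by either or both of the following.

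\begin{setup} \label{th:classes}
A datum is \emph{tame} if:
\begin{itemize}
\item its type has an output of colour $+$ or an input of colour $-$;
\item parallel transport along $\partial S$ preserves $0 \in \bR$;
\item $K|\partial S$ vanishes on the relevant $L$.
\end{itemize}
A datum is \emph{split} if:
\begin{itemize}
\item its type has at most one output;
\item $K|\partial S$ vanishes on the relevant $L^+$;
\item near $M$, $J$ is a product, and $K$ is $\beta \otimes \half|w-i|^2$ plus a term pulled back from $M$. Here $\beta \in \Omega^1(S)$ vanishes along $\partial S$ and equals $\alpha_\zeta\,dt$ on each end $\zeta$.
\end{itemize}
We refer to the three resulting classes as $\tame$, $\spl$ and $\tame\spl$.
\end{setup}

Each class is closed under gluing an output to an input with the same colour and labels. The data defining $\scrA_q$ are of class $\tame\spl$, and those defining $\delta_q$ are of class $\tame$. In a compact family, the compact subset of $E$ and the neighbourhood of $M$ are understood to be uniform.

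\begin{lemma} \label{th:contractible}
For each class, and each type allowed in it, the space of data is weakly contractible.
\end{lemma}

\begin{proof}
The complex structures and ends form contractible spaces, and so does the group of diffeomorphisms fixing the punctures. The divisor ranges over a symmetric product of the open disc, which is also contractible.

Next consider $A$. Substituting $(s,t) \mapsto (-s,1-t)$ turns an end of colour $-$ into an end of the opposite direction, carrying a positive connection. For tame types, the outcome has at least one negative end. Then \cite[Lemma 6.4]{V} says that the space of connections is weakly contractible.

For the class $\spl$, there is no condition on $A|\partial S$. Write $A = (aw+b)\partial_w$. The curvature condition forces $da=0$, and the closed forms $a$ with given restrictions to the ends make up a nonempty affine space. Given $a$, a gauge transformation by rescalings reduces us to $a=0$. Then $b$ is subject only to $db \leq 0$, and is a prescribed closed form on the ends. That is a convex condition, satisfied by the closed extensions.

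Finally, $\beta$ and $K$ range over nonempty affine spaces. The conditions on $J$ are pointwise, and define contractible spaces.
\end{proof}

When $\Xi$ is reduced, a \emph{solution} is a map $u: S \to E$ with the given boundary conditions, asymptotic to chords, and satisfying
\[
(du - Y)^{0,1} = 0, \qquad u \cdot \Omega_E = m, \qquad u(\Xi) \subset \Omega_E.
\]
Here $Y$ is the Hamiltonian vector field of $K$. By positivity of intersections, $u^{-1}(\Omega_E) = \Xi$.

\subsection{The fibre as a barrier}
The following extends \cite[Lemma 7.8]{V} to our situation, with the same idea of proof.

\begin{lemma} \label{th:barrier}
Let $u$ be a solution for a split datum, not contained in $M$. Then $u$ avoids $M$, and its output (if there is one) is not in $M$. Moreover, $u(\partial S)$ lies entirely over $\{y>1\}$, or entirely over $\{y<1\}$.
\end{lemma}

\begin{proof}
Put $v = p(u)-i$. Where $u$ is close to $M$, the function $v$ satisfies an equation $\bar\partial v + Bv = 0$, with imaginary boundary values. So its zeros are isolated and have finite positive order. At an end whose limit lies in $M$, the leading term of $v$ is (see e.g.\ \cite{RS})
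\[
c\,i\exp\big(-(\alpha_\zeta + \pi l)s - \pi i l t\big), \qquad c \in \bR \setminus \{0\}.
\]
The integer $l$ is $\geq 0$ at an input, and $\leq -1$ at an output.

The images of $\partial S$ and of the limiting chords meet the real axis only at $0$. Hence the degree of $v$ over a real number $\rho \neq 0$ is defined and locally constant. It vanishes, as one sees by taking $|\rho|$ large. For small $\rho$, the sum of the degrees over $\rho$ and $-\rho$ consists of local contributions. These are $2d$ for an interior zero of order $d$, $d$ for a boundary zero of order $d$, and $|l|$ for an end as above.

Therefore there are no zeros, and $l=0$ always. In particular, no output is in $M$. At every end, the two adjacent boundary arcs now lie on the same side of $M$, which proves the last statement.
\end{proof}

We call $u$ \emph{upper} or \emph{lower} accordingly. An upper solution has no lower chords as limits, and vice versa.

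For a solution contained in $M$, the linearized operator is the sum of that in $M$ and of a normal operator, whose index is $1$ minus the number of outputs. With one output, the normal operator is invertible \cite[Lemma 5.1]{V}. With no outputs, it is onto \cite[Lemma 5.3]{V}, so it has one-dimensional kernel. The winding number count in the proof of \cite[Lemma 5.1]{V} shows that a generator has no zeros, and has $l=0$ at each end. Hence, after possibly changing its sign, it points upwards along all of $\partial S$.

\subsection{Compactness}
\begin{lemma} \label{th:compact}
For a compact family of tame data, possibly with breaking, the solutions have bounded energy and remain in a compact subset of $E$. For split data, the same is true of the solutions with boundary on the $L^+$.
\end{lemma}

\begin{proof}
There are finitely many chords, and $m$ is fixed, so the topological energy is bounded. The curvature term in the energy identity is bounded on compact subsets of $E$, and has the favourable sign at infinity. There is no boundary term, since $K|\partial S$ vanishes along the boundary values under consideration.

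In the tame case, reverse the ends of colour $-$. The claim is then \cite[Proposition 7.11]{V}, whose proof uses only the conditions at infinity.

In the split case, suppose that a sequence leaves every compact subset. As in that proof, Gromov compactness in $\bar E$ gives a connected limit which meets $\partial_\infty E$. This limit is a disc or a strip, possibly with bubbles. Apply \cite[Lemma 7.9]{V} to the interior of each component: it says that the preimage of $\partial_\infty E$ is open and closed. But the boundary of the limit lies on the compact sets $L^+$, which is a contradiction.
\end{proof}

\begin{lemma} \label{th:negative-complex}
$U^-$ is a subcomplex of $V^-$, and the inclusion is a quasi-isomorphism.
\end{lemma}

\begin{proof}
We adapt the argument of \cite[Lemma 8.7]{V}. Let $\tilde H$ agree with $H^-$ above $R$, and equal $-\alpha/y$ over $\{y \leq 1+3r/4\}$. All its chords lie above $R$. Choose continuation maps between $H^-$ and $\tilde H$, and homotopies from their compositions to the identity. In all of them, keep the connection fixed, keep the Hamiltonian equal to $-\alpha/y$ over $R$, and keep $p$ holomorphic there. This does not obstruct transversality, since no chord lies over $R$.

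For a solution $u$ of any of these equations, or of Floer's equation, put
\[
v(s,t) = p(u(s,t)) - i(1+r/2) - \alpha(\half - t).
\]
This function is holomorphic near its zeros. For $t=0$, its only possible real value is $-\alpha/2$, and for $t=1$ it is $\alpha/2$. Suppose that the input is upper and the output is not. Then $\mathrm{im}(v)$ is positive for $s \gg 0$ and negative for $s \ll 0$. So $v$ has winding number $-1$ along the boundary of a large rectangle, which is impossible.

Thus the upper chords span subcomplexes, which all our maps preserve. The quotient $V^-/U^-$ is therefore homotopy equivalent to the corresponding quotient for $\tilde H$, which is zero.
\end{proof}

\section{Acyclic families} \label{sec:cells}

\subsection{Trees}
We will construct a set of \emph{basic cells}. Each one has a type, a class, and a compact oriented parameter space. A cell of class $\tame\spl$ counts as belonging to all three classes.

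A \emph{tree} of class $X$ is obtained by joining finitely many basic cells of class $X$, outputs to inputs, with matching colours and labels. At least one puncture must remain free. Each internal edge is declared to be \emph{broken}, \emph{variable} or \emph{glued}. The parameter space $|T|$ is the product of the parameter spaces of the vertices, and of one interval $[0,1]$ for each variable edge. The endpoints $0$ and $1$ of that interval are identified with the trees where the edge is broken and glued, respectively. A \emph{glued tree} is one whose edges are all glued.

To begin, take the moduli spaces that define $\scrA_q$ and $\delta_q$ in \cite[Section 4]{V}, with all possible labels:
\begin{equation} \label{eq:old-spaces}
\bar\scrR^{d+1;m}/\mathit{Sym}_m, \qquad \bar\scrR^{k+1,l+1;m}/\mathit{Sym}_m.
\end{equation}
Choose collars compatible with the product structure of their faces. The complements of the open collars are our first basic cells, of class $\tame\spl$ and $\tame$ respectively. Their faces are glued trees. Each space \eqref{eq:old-spaces} is tiled by the spaces $|T|$, where $T$ runs over the trees indexing its boundary strata, with all edges variable.

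The spaces \eqref{eq:old-spaces} are orbifolds, singular only where interior points collide. All our parameter spaces will be products of such orbifolds with cubes. We treat the singular loci as additional strata, of codimension $\geq 2$.

For each Floer datum, we also include a zero-dimensional \emph{stationary} cell of class $\tame\spl$. It has one input and one output, and will carry that Floer datum itself.

Now repeat the following step countably many times. For each class $X$ and each type $\tau$ allowed in it, add a new zero-dimensional cell $o$. For each glued tree $T$ of class $X$ made from previous cells, and each identification of its type with $\tau$, add a cell $cT$ of class $X$ with parameter space $|T| \times [0,1]$. Its faces are treated as follows.
\begin{itemize}
\item The face $|T| \times \{0\}$ is $T$.
\item The face $|T| \times \{1\}$ is projected to $o$.
\item If a face $F \subset |T|$ projects to $|T'|$, then $F \times [0,1]$ is projected to $|cT'|$.
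\end{itemize}
Call a face \emph{degenerate} if its projection lowers dimension.

Let $C^X_*(\tau)$ be the free abelian group generated by the trees of class $X$, with an identification of their type with $\tau$, graded by dimension. The differential $\partial$ is the signed sum of the nondegenerate codimension one faces. Let $\aug$ send zero-dimensional trees to $1$, and all others to $0$. Then
\begin{equation} \label{eq:cone}
\partial(cT) = T - c(\partial T) - \aug(T)\,o,
\end{equation}
which shows inductively that $\partial^2=0$. Joining two trees by a broken edge defines associative \emph{composition} maps between these complexes. The cyclic group of symmetries of $\tau$ acts by changing the identification.

\begin{lemma} \label{th:acyclic}
$\aug: C^X_*(\tau) \to \bZ$ is a quasi-isomorphism.
\end{lemma}

\begin{proof}
Filter by the total dimension of the vertices. On the associated graded, each edge contributes the cellular chain complex of an interval. So the inclusion of the subcomplex of glued trees is a quasi-isomorphism. In that subcomplex, any cycle with zero augmentation belongs to a finite stage of the construction, and becomes a boundary at the next stage by \eqref{eq:cone}.
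\end{proof}

\subsection{Choosing the data}
To each tree $T$ without broken edges, we associate a family of data over $|T|$, of the class of $T$. On a face which projects to $|T'|$, it must be the pullback of the family for $T'$. Near a face where an edge is broken, it must be consistent with gluing, in the usual sense \cite[Section 9i]{book}, \cite[Section 4b]{V}.

On the tiles of \eqref{eq:old-spaces} and their faces, we use the data defining $\scrA_q$ and $\delta_q$. We take them to be generic on the faces of the tiling as well. On the remaining trees we proceed by induction on dimension. The family is already given on the boundary, gluing extends it to a neighbourhood of the broken faces, and Lemma \ref{th:contractible} extends it to the interior. No invariance under rotation is required, because a tree and its rotated copies are separate generators.

Each extension is chosen generically. The expected dimension of the space of solutions over an open stratum is
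\[
e = \dim(\text{stratum}) + \mathrm{index} - 2m.
\]
We need these spaces to be regular, and free of bubbling and of collisions in $\Xi$ when $e \leq 1$. For split data, we need the same for the solutions in $M$.

Regularity is standard for solutions which pass through a region where the data can be perturbed freely. The exceptions are solutions for split data that stay close to $M$. For them the equation decouples. The fibre part is regular by genericity in $M$, and the normal part by the discussion after Lemma \ref{th:barrier}.

Bubbling is handled as in \cite[Sections 4c--4e and 9a]{V}, following \cite{CM,PS}. A nonconstant bubble has positive intersection number with $\Omega_E$. So bubbles only form at limits of points of $\Xi$, and hence are spheres. Suppose that the limiting divisor has multiplicities $l_1,\dots,l_r$. That is a condition of codimension $\sum 2(l_i-1)$ on the parameter. At a simple point without bubbles, the principal component meets $\Omega_E$, which has codimension $2$. At any other point of the divisor, it is tangent to $\Omega_E$ or meets a nonconstant sphere. Both conditions have codimension at least $4$, the second one because $c_1(E)=0$. If there are $b$ points of this second kind, the dimension is at most $e-2b$, as required. The same count applies in $M$.

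\begin{remark} \label{th:union}
Suppose that the construction has been carried out twice, with the same data for $\scrA_q$. Take the union of the two sets of cells, keeping the two choices of negative Floer data as separate colours, and resume adding cones. This embeds both sets of complexes into a third one with the same properties.
\end{remark}

\subsection{Counting solutions}
Let $\sigma$ be a boundary type with $k$ outputs. Put $\lambda = \bZ[-n]$, and let $O(\sigma) = \lambda^{-1} \otimes \lambda^{\otimes k}$, with one factor for each output. The usual orientation theory caps off the ends, and identifies the determinant line of a closed disc with $\lambda$; see \cite[Sections 11--12]{book} and \cite[Section 4h]{V}. It shows that signed counts of solutions are naturally twisted by $O(\sigma)$, compatibly with gluing and rotation. With a formal variable $\mathbf t$ of degree $2$, set
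\[
\scrC^X(\sigma) = \prod_{m \geq 0} C^X_{-*}(\sigma,m) \otimes O(\sigma)\,\mathbf t^m, \qquad
\scrO(\sigma) = \prod_{m \geq 0} O(\sigma)\,\mathbf t^m.
\]
The augmentation $\scrC^X \to \scrO$ respects composition and rotation.

To a tree without broken edges, associate the count of isolated solutions, multiplied by $q^m$. To a general tree, associate the composition of the counts for its pieces. We use three versions of this.
\begin{itemize}
\item For tame trees, $\op^{\tame}$ counts all solutions. It acts on $V^\pm[[q]]$.
\item For split trees, $\op^{\spl}$ acts on $\bar V^\pm[[q]]$, where $\bar V^\pm$ is the quotient by the subcomplex of lower chords (so $\bar V^+ = V^+$). With one output, it counts solutions that are upper or contained in $M$. With no outputs, it counts upper solutions.
\item For split trees, $\op^M$ counts isolated solutions of the equation in $M$. It acts on $(\bar V^\pm/U^\pm)[[q]]$. We also regard it as an operation on $\bar V^\pm[[q]]$ which vanishes on upper chords.
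\end{itemize}
Below, $d$ is the differential on multilinear maps induced by the Floer differentials.

\begin{proposition} \label{th:count}
(i) $\op^{\tame}$ is a chain map.

(ii) For types with one output, $\op^{\spl}$ is a chain map. If one input is upper, so is the output, and the operation induced on $\bar V^\pm/U^\pm$ is $\op^M$.

(iii) For types without outputs, we have the Stokes formula
\begin{equation} \label{eq:stokes}
d\,\op^{\spl}(c) = \op^{\spl}(\partial c) + \op^M(c).
\end{equation}

(iv) For $c \in \scrC^{\tame\spl}$, the operations $\op^{\tame}(c)$ and $\op^{\spl}(c)$ agree if one input is upper, or if there is an output of colour $+$.
\end{proposition}

\begin{proof}
(i) Use Lemma \ref{th:compact} and regularity. An end of a one-dimensional moduli space either splits off one Floer strip, or lies over the interior of a codimension one face. A degenerate face carries no isolated solutions, since its data are pulled back from a regular family of lower dimension. By the gluing theorem, a broken face contributes a composition. This gives the desired relation.

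(ii) By Lemma \ref{th:barrier}, the solutions being counted are exactly those whose output is not lower. Equivalently, they are those with boundary on the $L^+$. The first description is preserved under gluing, and the second one under limits. So the previous argument applies. The other statements follow from the same lemma.

(iii) It suffices to consider a tree without broken edges. Take a limit of upper solutions. Its components have boundary on the $L^+$, and exactly one of them has no output; call that the root. If the root is upper, then so are all nearby glued solutions. Such limits contribute as in (i).

Suppose instead that the root is contained in $M$. Then so are all its inputs, and hence all other components, by Lemma \ref{th:barrier}. The expected dimension in $M$ is one less than that in $E$. So this cannot happen for a zero-dimensional moduli space. For a one-dimensional one, the limit must be an isolated unbroken solution in $M$, over the interior of the parameter space.

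Conversely, such a solution is a regular point of the one-dimensional space of all solutions in $E$. The tangent space there is the kernel of the normal operator, whose generator points upwards along $\partial S$. So the solutions on one side of this point are upper, and those on the other side are lower. Each isolated solution in $M$ therefore accounts for exactly one end.

The determinant line in $E$ is the product of that in $M$ and of the normal kernel. The upward orientation of that kernel is preserved under gluing and capping off, because its generator has no zeros. So the sign of each end is the sign of the solution in $M$, up to one overall sign, which we absorb into the convention for $\op^M$.

(iv) Apply Lemma \ref{th:barrier} to each piece of a tree. An upper input makes its piece upper, and then the output of that piece is upper too. Continuing in this way, the last piece is upper. If there is an output of colour $+$, the last piece is not lower in any case. Going back from the last piece towards the inputs, one sees that no piece is lower.
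\end{proof}

The construction of this section applies equally to the closed manifold $M$, with $\lambda = \bZ[1-n]$ and with no restriction on types. We carry it out starting with the restrictions to $M$ of all split trees, together with the spaces defining the diagonal class of $\scrB_q$. This gives complexes $\scrC^M$ to which $\op^M$ extends, and for which Lemma \ref{th:acyclic} and Proposition \ref{th:count}(i) hold.

\section{Lifting from Frobenius algebras} \label{sec:lifting}

\subsection{Universal structures}
The notions in Section \ref{sec:algebra} are collections of multilinear maps, and their equations only involve composition along planar trees and rotation. So they still make sense if multilinear maps are replaced by elements of $\scrC^X(\sigma)$, with $\partial$ taking the place of the Floer differential. We call the resulting objects \emph{universal}, and mark them with a tilde. A dual space in the source of a map corresponds to an output, and one in the target to an input.

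For instance, the spaces \eqref{eq:old-spaces}, written as sums of tiles, are a universal $A_\infty$-structure $\tilde\mu$ of class $\tame\spl$ and a universal bimodule map $\tilde\delta$ of class $\tame$. Counting solutions turns them into $\mu_{\scrA_q}$ and $\delta_q$.

Standard identities, such as the Jacobi identity, $L_Q^2=0$, and the naturality of pullback, are proved by cancelling trees in pairs. Hence they hold universally. In each formula, only finitely many terms contribute to a given type. The same remarks apply to $\scrO$, and the augmentation of a universal object is an object over $\scrO$, which we mark with a bar.

\begin{lemma} \label{th:lift}
Fix a class $X$, in which all the types concerned are allowed. Work over $\bZ$ if each operation has a distinguished puncture, and over $\bQ$ otherwise.

(i) Consider a complex of universal bimodule maps, cyclic cochains, closed two-forms, or functions of fixed order on the double. Then the augmentation is onto and has acyclic kernel. In particular, a cocycle over $\scrO$ lifts to a universal cocycle, uniquely up to coboundaries. The same holds for forms vanishing on a subcategory.

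(ii) An $A_\infty$-structure, a pre-Calabi-Yau structure, or a functor over $\scrO$ lifts to a universal one (for functors, we are given lifts of the source and target). If some components have already been lifted, and their equations involve no other components, the lift can be chosen to extend them.
\end{lemma}

\begin{proof}
In each case, the underlying graded group is a product of groups $C^X_*(\tau)$, or over $\bQ$, of direct summands of finite sums of them. The summands are cut out by invariance under rotation and by closedness of forms; both conditions commute with $\partial$. By Lemma \ref{th:acyclic}, every $\partial$-cycle with zero augmentation is therefore a $\partial$-boundary. We argue by induction on the dimension of chains, which we indicate by a subscript.

(i) Surjectivity is clear. The differential is $\partial + N$, where $N$ does not lower dimension. Let $z$ be a cocycle with $\aug(z)=0$. Suppose that $y_1,\dots,y_j$ have been found such that $z - (\partial+N)(y_1+\cdots+y_j)$ vanishes in dimensions $<j$. Its $j$-dimensional part is then a $\partial$-cycle with zero augmentation, and we choose $y_{j+1}$ to bound it. In the end, $\sum y_j$ is a primitive of $z$.

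(ii) The equation has the form $\mathcal E(x) = \partial x + \Phi(x) = 0$, where $\Phi$ is a sum of compositions. There is an identity
\[
\partial \mathcal E(x) + \Psi_x(\mathcal E(x)) = 0,
\]
with $\Psi_x$ linear and not lowering dimension. For a Maurer-Cartan equation, $\Psi_x$ is the bracket with $x$. For a functor, it is the sum of the compositions with the two $A_\infty$-structures.

Choose $x_0$ with the prescribed augmentation. Suppose that $x = x_0+\cdots+x_j$ solves the equation in dimensions $<j$. By the identity above, $\mathcal E(x)_j$ is a $\partial$-cycle. Its augmentation is zero; for $j=0$, this is the equation over $\scrO$. Choose $x_{j+1}$ with $\partial x_{j+1} = -\mathcal E(x)_j$. For components that were given in advance, the given choice works.
\end{proof}

\subsection{The strict model} \label{subsec:strict}
Let $\scrX$ be the category with our set of objects, in which each morphism space is $H^*(S^n)$. It has a product, units, a trace $\int$ of degree $-n$, and a copairing inverse to $\int ab$. By the Frobenius axioms, a composition of these operations along a planar tree depends only on the boundary type, up to the Koszul signs recorded by $O(\sigma)$. It is also nonzero. Thus $\scrO$ acts faithfully on $\scrX[[\mathbf t]]$, with both colours acting in the same way, and we can check identities over $\scrO$ there.

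The zero-dimensional spaces among \eqref{eq:old-spaces} are $\scrR^{3;0}$, $\scrR^{1;1}$ and $\scrR^{1,1;0}$. Hence, after normalizing signs, $\bar\mu$ consists of the product and the central curvature $\pm\mathbf t \cdot 1$, while $\bar\delta$ is the copairing. Consider the curved dg category
\[
\scrX[\eps] = \scrX \oplus \eps\scrX, \qquad |\eps| = -1, \quad \eps^2 = 0, \quad d\eps = 1.
\]
The trace $a + \eps b \mapsto \int b$ makes it cyclic of dimension $n-1$. The subcategory $\scrX$ and the subspace $\eps\scrX$ are isotropic, so the pairing gives an isomorphism
\[
\bar G: \scrX[\eps] \longrightarrow \scrX \oplus \scrX^\vee[1-n]
\]
which is the identity on $\scrX$. We choose its sign so that $d$ becomes $\bar\delta$. Then $\bar G$ identifies $\scrX[\eps]$ with the double of the pre-Calabi-Yau structure $\bar\fm = \bar\mu + \bar\delta$. Write $\bar\omega = \bar G^*\omega_{\scrD}$.

Let $\bar\eta$ be the constant two-form on $\scrX[\eps]$ given by $(a+\eps b, a'+\eps b') \mapsto \pm\int aa'$. The product contributes nothing to $L_Q\bar\eta$, by cyclicity. Neither does the curvature, since $\bar\eta$ is constant. The differential contributes the pairing between $\scrX$ and $\eps\scrX$. So, for the right choice of sign,
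\begin{equation} \label{eq:exact}
L_Q\bar\eta = \bar\omega.
\end{equation}

\subsection{The Calabi-Yau structure of the fibre} \label{subsec:fibre}
Apply the same reasoning to $\scrC^M$. The pairing of the strict model is a cocycle in the complex of closed two-forms. Lift it by Lemma \ref{th:lift}(i), and apply $\op^M$. The result is a form $\omega_{\scrB}$ on $\scrB_q$.

Its class is independent of the lift, and of the cells by Remark \ref{th:union}. Only its overall sign is a convention, which we fix in Section \ref{subsec:forms}. At $q=0$, its constant term is the count for a zero-dimensional chain with two inputs and augmentation $\pm 1$. Up to chain homotopy, that is the Poincar\'e duality pairing in the Floer theory of $M$. So $[\omega_{\scrB}]$ is a Calabi-Yau structure.

\section{The main construction} \label{sec:main}

\subsection{A model for the fibre} \label{subsec:model}
In this subsection we work over $\bZ$. Consider universal $A_\infty$-structures on $V^+ \oplus \eps V^-$ in which an output in $\eps V^-$ requires at least one input in $\eps V^-$. This condition is preserved by composition, and all the resulting types are allowed in the class $\tame\spl$. By Lemma \ref{th:lift}(ii), there is such a structure of class $\tame\spl$, which lifts $\scrX[\eps]$ and extends $\tilde\mu$.

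By Proposition \ref{th:count}(ii),(iv), counting solutions makes
\[
\scrF_q = (V^+ \oplus \eps U^-)[[q]]
\]
into a curved $A_\infty$-category containing $\scrA_q$, and it does not matter whether we use $\op^{\tame}$ or $\op^{\spl}$. The projection which kills all upper chords is a strict functor $\pi: \scrF_q \to \scrB_q$ extending $\scrQ_q$.

\begin{lemma} \label{th:pi}
$\pi$ is a filtered quasi-isomorphism.
\end{lemma}

\begin{proof}
At $q=0$, the kernel of $\pi$ is the cone of a map $\gamma: U^- \to U^+$. This is the count for a zero-dimensional split chain with augmentation $\pm 1$. Take a zero-dimensional split cell with an input of colour $+$ and an output of colour $-$. By Lemma \ref{th:acyclic}, both compositions are homologous in $\scrC^{\spl}$ to stationary cells, up to sign. Stationary cells act as the identity. All these operations preserve upper chords, by Proposition \ref{th:count}(ii). So $\gamma$ is a chain homotopy equivalence.
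\end{proof}

\begin{lemma} \label{th:duality}
Take a zero-dimensional tame chain with augmentation $\pm 1$, having one input of each colour and no outputs. The resulting map $U^- \to (V^+)^\vee[-n]$ is a quasi-isomorphism.
\end{lemma}

\begin{proof}
The type with one output of each colour is also allowed in the class $\tame$. Composing our chain with a zero-dimensional cell of that type, along either colour, gives a chain homologous to a stationary cell, up to sign. So $V^- \to (V^+)^\vee[-n]$ is a homotopy equivalence. Now apply Lemma \ref{th:negative-complex}.
\end{proof}

\subsection{The pre-Calabi-Yau structure}
We pass to rational coefficients. Let $\tilde\delta^\dagger$ be obtained from $\tilde\delta$ by exchanging the two outputs. Both are cocycles with augmentation $\bar\delta$, hence cohomologous by Lemma \ref{th:lift}(i). Put
\[
\tilde\fm_1 = \tilde\mu, \qquad \tilde\fm_2 = \half(\tilde\delta + \tilde\delta^\dagger).
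\]
These satisfy the Maurer-Cartan equation in orders $1$ and $2$. Every type with an output of colour $+$ is allowed in the class $\tame$. So Lemma \ref{th:lift}(ii) extends them to a universal pre-Calabi-Yau structure $\tilde\fm$ lifting $\bar\fm$. We define $\fm$ by applying $\op^{\tame}$ and including the Floer differential. Concretely, the $q^m$ term of $\fm_k$ with $d$ inputs counts discs with $k$ outputs, over a rational chain of dimension $d+2k-4+2m$.

By Remark \ref{th:union}, two choices $\tilde\fm$ and $\tilde\fm'$ may be assumed to lie in the same complexes. Suppose that they agree in orders $<k$, where $k \geq 2$. Their difference in order $k$ is a cocycle for $\partial + \{\tilde\mu,\cdot\}$, with zero augmentation. By Lemma \ref{th:lift}(i) it has a primitive with zero augmentation. The gauge transformation generated by that primitive makes the two structures agree in order $k$, and changes neither the lower orders nor the augmentation. The successive gauge transformations converge. This proves Theorem \ref{th:main}(i).

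\subsection{The functor to the double}
We want a universal functor $\tilde G$, from the structure in Section \ref{subsec:model} to the double of $\tilde\fm$, which lifts $\bar G$. On words without a letter from $\eps V^-$, define it to be the inclusion of $V^+$ into the double. Its one nonzero component there is a formal identity map, and the functor equations hold for such words.

All other components have an input of colour $-$. Those with values in $V^+$ are discs with one output. Those with values in the dual are discs with no outputs, and with one additional input of colour $+$. Both kinds are allowed in the class $\tame$. Their equations are sums of trees whose vertices come from $\tilde G$, $\tilde\fm$, and Section \ref{subsec:model}, so they also take place in $\scrC^{\tame}$. Hence Lemma \ref{th:lift}(ii) provides $\tilde G$.

Apply $\op^{\tame}$, and restrict the inputs of colour $-$ to $U^-$. The result is a functor $G: \scrF_q \to \scrD_q$ which is the inclusion on $\scrA_q$. At $q=0$, its linear term is the identity on the subcomplex $V^+$. On the quotient, it is a map of the kind considered in Lemma \ref{th:duality}. So $G$ is a filtered quasi-isomorphism.

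\subsection{Comparing the forms} \label{subsec:forms}
First consider universal closed two-forms on $V^+ \oplus \eps V^-$ which vanish on $V^+$. Each of their terms has an input of colour $-$, so the types are allowed in the class $\tame\spl$. Lift $\bar\omega$ to a cocycle $\tilde\omega$ of that kind, and of that class. The pullback $\tilde G^*\omega_{\scrD}$ is another such cocycle, of class $\tame$, with the same augmentation. By Lemma \ref{th:lift}(i), they are cohomologous in the class $\tame$. On $\scrF_q$, all inputs of colour $-$ are upper. So Proposition \ref{th:count}(i),(iv) gives
\begin{equation} \label{eq:first}
[G^*\omega_{\scrD}] = [\op^{\tame}(\tilde\omega)] = [\op^{\spl}(\tilde\omega)].
\end{equation}

Next, pass to the class $\spl$, where discs having only inputs of colour $+$ are allowed. We can therefore drop the condition of vanishing on $V^+$. By \eqref{eq:exact} and Lemma \ref{th:lift}(i), there is a universal closed two-form $\tilde\eta$ of class $\spl$ with
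\[
\aug(\tilde\eta) = \bar\eta, \qquad (\partial + L_Q)\tilde\eta = \tilde\omega.
\]
Since $\tilde\omega$ vanishes on $V^+$, the restriction of $\tilde\eta$ to $V^+$ is a cocycle. It lifts the pairing of the strict model, so its image under $\op^M$ represents $\pm[\omega_{\scrB}]$. The other terms of $\tilde\eta$ have an upper input when evaluated on $\scrF_q$, so they do not contribute to $\op^M$. The Stokes formula \eqref{eq:stokes} now says that
\begin{equation} \label{eq:second}
L_Q\,\op^{\spl}(\tilde\eta) = \op^{\spl}(\tilde\omega) - \pi^*\omega_{\scrB},
\end{equation}
for that representative of $[\omega_{\scrB}]$. This formula also fixes our convention for the sign of $\omega_{\scrB}$.

Together with Lemma \ref{th:pi}, equations \eqref{eq:first} and \eqref{eq:second} prove Theorem \ref{th:main}(ii). Part (iii) follows by Lemma \ref{th:moser}.

\subsection{The integral statement}
We return to $\bZ[[q]]$. The trace $\int$ is a cyclic cocycle on $\scrX$. Lift it to a universal cyclic cocycle $\tilde\phi$ of class $\spl$ on $V^+$, and set
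\[
\phi_{\scrA} = \op^{\spl}(\tilde\phi), \qquad \phi_{\scrB} = \op^M(\tilde\phi).
\]
Then \eqref{eq:relative} follows from \eqref{eq:stokes}. The map $\phi_{\scrB}^\sharp$ is a filtered quasi-isomorphism, for the same reason as in Section \ref{subsec:fibre}. It remains to study $\kappa$.

The operations of $\scrF_q$ with exactly one input in $\eps U^-$ make $\scrU_q = U^-[[q]]$ into an $\scrA_q$-bimodule. They also define a bimodule map $\gamma_q: \scrU_q \to \scrI_q = \ker(\scrQ_q)$. This is a filtered quasi-isomorphism, by the proof of Lemma \ref{th:pi}. It comes from a universal map $\tilde\gamma$ of class $\tame\spl$, whose augmentation we normalize to be the identity.

Lift the isomorphism $\scrX \to \scrX^\vee[-n]$ inverse to $\bar\delta$ to a universal bimodule map $\tilde\kappa^-: V^- \to (V^+)^\vee[-n]$ of class $\tame\spl$. Its count $\kappa^-: \scrU_q \to \scrA_q^\vee[-n]$ is a filtered quasi-isomorphism, by Lemma \ref{th:duality}. Comparing augmentations, and using Lemma \ref{th:lift}(i), we find homotopies
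\[
\tilde\phi^\sharp\,\tilde\gamma \simeq \tilde\kappa^- \;\text{ in the class } \spl, \qquad
\tilde\delta\,\tilde\kappa^- \simeq \tilde\gamma \;\text{ in the class } \tame
\]
(after changing the sign of $\tilde\phi$, if necessary).

When evaluated on $\scrU_q$, all these operations have an upper input. So the last term in \eqref{eq:stokes} vanishes, and the two ways of counting $\tilde\kappa^-$ agree. Writing $\iota: \scrI_q \to \scrA_q$ for the inclusion, we get
\[
\kappa\gamma_q \simeq \kappa^-, \qquad \delta_q\kappa^- \simeq \iota\gamma_q.
\]
The first relation shows that $\kappa$ is a filtered quasi-isomorphism. Since $\gamma_q$ has a homotopy inverse, the two together give $\delta_q\kappa \simeq \iota$. This proves Theorem \ref{th:integral}.

\subsection{Consequences for bimodules} \label{subsec:consequences}
Let $\kappa'$ be a homotopy inverse of $\kappa$. Then $\delta_q \simeq \iota\kappa'$, so the composition of $\delta_q$ with restriction is nullhomotopic. For that nullhomotopy, the total complex $\{\scrA_q^\vee[-n] \to \scrA_q \to \scrQ_q^*\scrB_q\}$ is filtered quasi-isomorphic to that of the short exact sequence $\scrI_q \to \scrA_q \to \scrQ_q^*\scrB_q$. So it is filtered acyclic, which recovers \cite[Theorem 1.1]{V}.

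\begin{corollary}
Over $\bQ[[q]]$, represent $[\delta_q]$ by its symmetrization $\fm_2$. There is a filtered quasi-isomorphism $\mathit{Cone}(\fm_2) \simeq \scrQ_q^*\scrB_q$, compatible with the maps from $\scrA_q$, with the following property. Up to homotopy and an overall sign, it takes the tautological self-duality of the cone to the inverse of the diagonal class of $\scrB_q$.
\end{corollary}

\begin{proof}
Regard the functors in Theorem \ref{th:main}(ii) as maps of $\scrA_q$-bimodules. They identify $\omega_{\scrD}^\sharp$, which is the tautological self-duality, with $\omega_{\scrB}^\sharp$ up to homotopy.

Let $f$ be the composition of $\omega_{\scrB}^\sharp$ with the diagonal class of $\scrB_q$. It is a filtered quasi-isomorphism, by \cite[Lemma 4.11]{V}. It is also the count for a universal bimodule endomorphism in $\scrC^M$, whose augmentation is $\pm\mathit{id}$. By Lemma \ref{th:lift}(i), $f^2 \simeq \pm f$. Composing with a homotopy inverse gives $f \simeq \pm\mathit{id}$.
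\end{proof}

\end{document}
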